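\documentclass[onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bH}{\bar{H}}
\newcommand{\dec}{\rightsquigarrow}

\begin{document}
\title{The Confusion Ratio is Uncomputable: Turning Subgroup Tests into Zero-Error Source-Channel Coding Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm can approximate the best rate at which a memoryless source can be sent through a memoryless channel with zero error. This rate is the confusion ratio of two confusion hypergraphs. The result already holds for ordinary confusion graphs, where the rate is the graph information ratio. Given a Turing machine, we construct a source, a channel and a rational $\delta>0$ such that rate $1$ is achievable if the machine halts, and no rate above $1-\delta$ is achievable otherwise. It follows that no algorithmically generated family of converse bounds is complete, and that the asymptotic spectrum of graphs is uncomputable. The proof uses rank bounds over several finite fields to make one decoder behave like many, and then shows that every nearly optimal code contains a tuple of permutations. This gives a reduction from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick.
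\end{abstract}

\section{Introduction}

How many symbols of a memoryless source can be sent per use of a memoryless channel? If a vanishing error probability is allowed, the answer is the capacity of the channel divided by the rate of the source, and both numbers can be computed. If no error is allowed, the source and the channel can no longer be treated separately.

For an illustrative example, take a channel over $\mathbb{Z}_{5}$ which adds either $0$ or $1$ to its input. Take a source over $\mathbb{Z}_{5}$ for which the decoder may output either the symbol or the symbol plus $1$. Compressing the source costs $\log(5/2)$ bits per symbol, and the channel carries $\log\sqrt{5}$ bits per use \cite{lovasz}. Hence, separate coding sends about $0.88$ symbols per use. Sending the source uncoded achieves $1$.

The coding-logic correspondence of Li \cite{li} describes the channel and the source by confusion hypergraphs (\emph{hyperconfusions}) $\sX$ and $\sY$, and calls the best rate the \emph{confusion ratio} $\CR(\sX/\sY)$. For confusion graphs, this is the information ratio of Wang and Shayevitz \cite{ws}. One purpose of the correspondence is to compute optimal codes mechanically, which \cite{li} accomplishes for a range of one-shot tasks. For the confusion ratio, it gives a computable upper bound. Computable lower bounds come from searching over longer and longer codes. One may hope that better converse bounds will eventually close the gap, so that the rate can be found to any accuracy.

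In this paper, we show that this is impossible. \emph{The confusion ratio cannot be approximated by any algorithm, even if both hyperconfusions come from graphs} (Theorem \ref{thm:main}). The setting has one sender, one receiver and no memory, and the input to the algorithm is just a pair of finite graphs. Since the ratio is determined by the asymptotic spectrum of graphs \cite{zuiddam}, the spectrum is uncomputable as well (Corollary \ref{cor:spectrum}).

We start from the uncomputability of \emph{subgroup tests} \cite{bclv,bcv}, which ask whether some permutations of a finite set have prescribed patterns of fixed points. It is not hard to turn permutations into a code: we use them to wire source positions to channel positions. The difficulty is the converse, since a code is an arbitrary function of an arbitrarily long block. We overcome it in three steps.
\begin{itemize}
\item We attach different primes to different parts of the source and the channel. A rank bound modulo one prime ignores the parts attached to the others. Hence, each part of the source must be decodable from the matching part of the channel, as if it had its own receiver.
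\item We use disjunctions of hyperconfusions, which we call \emph{switches}. The noise chooses one side of each switch in the channel, and the decoder answers with one side of each switch in the source. Near the optimal rate, the answer must be approximately a permutation of the choices.
\item We restrict the channel alphabet so that certain pairs of variables are equal. This costs no rate only if certain products of these permutations have fixed points.
\end{itemize}
The resulting dictionary is given in Table \ref{tab:dict}.

\begin{table}[h]
\centering
\caption{Correspondence between subgroup tests and zero-error codes.}\label{tab:dict}
{\renewcommand{\arraystretch}{1.4}
\begin{tabular}{cc}
\hline
\textbf{Subgroup test} & \textbf{Zero-error source-channel code}\\
\hline
Point & Half of a channel letter\\
Generator & Two switches\\
Word & Route along which a variable is copied\\
Fixed point & Equality constraint that costs no rate\\
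Number of points & Twice the blocklength\\
Fraction of failing points & Loss of rate\\
\hline
\end{tabular}}
\end{table}

The rest of the paper proceeds as follows. Section \ref{sec:previous} discusses related work. Section \ref{sec:ratio} defines the confusion ratio and states the results. Section \ref{sec:tests} puts subgroup tests into a convenient form. Section \ref{sec:construction} constructs the source and the channel, and Section \ref{sec:reading} explains how permutations are recovered from a code. The proofs are in the appendix.

\subsection*{Notations}

All logarithms have base $2$, and $[n]:=\{1,\ldots,n\}$. The Hamming weight of $\alpha\in\mathbb{F}_{2}^{k}$ is $\mathrm{wt}(\alpha)$. The indicator vector of a set $I$ is $\mathbf{1}_{I}$. Products of permutations act from right to left. Sans-serif capitals denote hyperconfusions.

\section{Previous Works}\label{sec:previous}

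\subsection{Confusion Ratio and Information Ratio}

The information ratio \cite{ws} extends the zero-error capacity of Shannon \cite{shannon} to sources in which some pairs of symbols need not be distinguished. A related quantity appears in \cite{km}. Upper bounds from the Lov\'{a}sz number, the Haemers bound and the fractional chromatic number were studied in \cite{ws}. The extension to hypergraphs, with an upper bound in terms of hyperconfusion entropy, is due to \cite{li}. Zuiddam \cite{zuiddam}, building on Strassen \cite{strassen}, showed that the additive and multiplicative monotones of graphs form a complete family of asymptotic converse bounds. Our result shows that this family has no effective description.

\subsection{Undecidability in Information Theory}

Undecidability is known for the solvability of network coding \cite{linet}, for entropic representability of matroids \cite{ky}, and for membership in the closure of the entropic cone \cite{yashfe}. These works encode semigroups or groups in constraints on random variables, an idea we also use. They concern exact decision problems with many constraints, and do not rule out approximation of a rate. The logic underlying \cite{li} was recently shown to be undecidable \cite{ak,pawlowski}, which is again an exact statement.

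For point-to-point communication, uncomputability is known for channels with memory \cite{epg}, and related questions for quantum channels are studied in \cite{bmz}. Boche and Deppe \cite{bd} showed that zero-error capacity is not a computable function of a real transition matrix, since one cannot test whether an entry is zero. That obstacle is absent here. Alon and Lubetzky \cite{al06} showed that the independence numbers of graph powers can jump arbitrarily late.

\subsection{Subgroup Tests}

Subgroup tests were introduced by Bowen, Chapman, Lubotzky and Vidick \cite{bclv,bcv} to refute the Aldous-Lyons conjecture, by adapting the proof of $\mathrm{MIP}^{*}=\mathrm{RE}$ \cite{mip}. Their theorem, recalled in Section \ref{sec:tests}, is the source of uncomputability in this paper. Our contribution is the reduction.

\subsection{Rank Bounds and Dictatorships}

Rank bounds on zero-error codes go back to Haemers \cite{haemers}. Alon \cite{alon} combined the graphs of Frankl and Wilson \cite{fw} with rank bounds over two fields to disprove the additivity of Shannon capacity. Alon and Lubetzky \cite{al07} used many primes to control which coalitions of senders have a large capacity. We use the same kind of graphs, but apply the bounds to subcodes in order to obtain functional dependences. Our use of negatively correlated inputs together with the Friedgut-Kalai-Naor theorem \cite{fkn} follows Kalai's proof of a robust Arrow theorem \cite{kalai}.

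\section{The Confusion Ratio and its Uncomputability}\label{sec:ratio}

\subsection{Definitions}

A \emph{hyperconfusion} over a finite set is a nonempty downward closed family of subsets, called the confusable sets. The product $\sX^{\otimes n}$ consists of the subsets of $A_{1}\times\cdots\times A_{n}$ with $A_{1},\ldots,A_{n}\in\sX$. For a channel, a set of inputs is confusable if they can produce a common output. For a source, a set of symbols is confusable if they have a common acceptable reconstruction.

\begin{defn}[\cite{li}]
Let $\sX$ and $\sY$ be hyperconfusions over $\Omega$ and $\Gamma$. We write $\sX\sqsubseteq\sY$ if there is an encoder $f:\Gamma\to\Omega$ with $f^{-1}(A)\in\sY$ for all $A\in\sX$. The \emph{confusion ratio} is
\[
\CR(\sX/\sY):=\sup\{m/n:\,\sX^{\otimes n}\sqsubseteq\sY^{\otimes m}\}.
\]
\end{defn}

The relation $\sX^{\otimes n}\sqsubseteq\sY^{\otimes m}$ says that $m$ source symbols can be sent through $n$ channel uses with zero error. We only need the following special case.

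\begin{defn}
Consider a symmetric irreflexive relation on a finite set, whose related pairs are called \emph{distinguishable}. The sets that contain no distinguishable pair form a \emph{graphical} hyperconfusion.
\end{defn}

These sets are the cliques of the confusion graph. Products of graphical hyperconfusions are graphical, and two sequences are distinguishable if they are distinguishable at some position. For graphical $\sX,\sY$, an encoder witnesses $\sX\sqsubseteq\sY$ exactly when it maps distinguishable pairs to distinguishable pairs. Hence, $\CR(\sX/\sY)$ is the information ratio \cite{ws} of the two confusion graphs.

\subsection{Main Results}

The proofs of the following three results are in Appendix \ref{pf:main}.

\begin{thm}[Uncomputability of the confusion ratio]\label{thm:main}
There is an algorithm which takes a Turing machine $T$ and outputs graphical hyperconfusions $\sX,\sY$ and a rational $\delta\in(0,1)$ such that:
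\begin{itemize}
\item If $T$ halts, then $\sX^{\otimes n}\sqsubseteq\sY^{\otimes n}$ for some $n\ge1$, and hence $\CR(\sX/\sY)\ge1$.
\item If $T$ does not halt, then $\CR(\sX/\sY)\le1-\delta$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
The following statements hold for graphical hyperconfusions.
\begin{itemize}
\item (No approximation) No algorithm takes $\sX,\sY$ and a rational $\gamma>0$, and outputs $\CR(\sX/\sY)$ within $\gamma$.
\item (No blocklength bound) No computable function of $\sX,\sY,\gamma$ bounds the blocklength needed to achieve the rate $\CR(\sX/\sY)-\gamma$.
\item (No complete converse) Suppose an algorithm takes $\sX,\sY$ and lists valid rational upper bounds on $\CR(\sX/\sY)$. Then there is a pair with $\CR(\sX/\sY)<1$ for which every listed bound is at least $1$.
\end{itemize}
\end{cor}

The \emph{asymptotic spectrum of graphs} \cite{zuiddam} is the set $\Phi$ of nonnegative functions $\phi$ on confusion graphs with the following properties: $\phi$ is additive under disjoint union, multiplicative under $\otimes$, equal to $1$ on a single vertex, and satisfies $\phi(\sX)\ge\phi(\sY)$ whenever $\sX\sqsubseteq\sY$.

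\begin{cor}\label{cor:spectrum}
No algorithm takes graphical $\sX,\sY$ and a rational $\gamma>0$, and outputs a finite subset of $\mathbb{Q}^{2}$ within Hausdorff distance $\gamma$ of $\{(\phi(\sX),\phi(\sY)):\,\phi\in\Phi\}$.
\end{cor}

We note two limits of these results. The gap $\delta$ depends on $T$, so we do not rule out approximation within a fixed constant factor. Also, our sources have confusable pairs, so we do not determine whether the Shannon capacity of a graph can be approximated.

\section{Subgroup Tests and Wiring Problems}\label{sec:tests}

A \emph{subgroup test} consists of a finite set $S_{0}$ of generators, a finite set $K_{0}$ of words in the free group on $S_{0}$, and a family $\mathcal{A}$ of subsets of $K_{0}$. A \emph{finite action} assigns to each generator a permutation of a common nonempty finite set. A point $u$ \emph{passes} if $\{g\in K_{0}:\,gu=u\}\in\mathcal{A}$.

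\begin{thm}[\cite{bclv,bcv}]\label{thm:bclv}
There is an algorithm which takes a Turing machine $T$ and outputs a subgroup test and a rational $\lambda_{0}>0$ with the following properties. If $T$ halts, then there is a finite action in which every point passes. If $T$ does not halt, then in every finite action, at least a fraction $\lambda_{0}$ of the points fail.\footnote{This is the main theorem of \cite{bcv} on tailored games, composed with the completeness and soundness of the associated subgroup test in \cite{bclv}. There, a test is a distribution over finitely many challenges. Here, a point passes if it passes all challenges of positive probability, which preserves both properties.}
\end{thm}

A subgroup test may require a point to be moved by a word, whereas our channel will only enforce equations. We therefore use a variant in which the only source of movement is one fixed involution.

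\begin{defn}\label{def:wiring}
A \emph{wiring problem} $\mathcal{W}=(S,K,\rho_{0},\mathcal{L})$ consists of a finite set $S$ of symbols, a finite set $K$ of nonempty words over $S\cup S^{-1}$, a word $\rho_{0}\in K$, and a nonempty family $\mathcal{L}$ of subsets of $K\backslash\{\rho_{0}\}$, called \emph{labels}. Each symbol occurs in some word, and occurs at most once in each word, counting $s$ and $s^{-1}$ together.

A \emph{wiring} of size $n$ is a family $(P_{s})_{s\in S}$ of permutations of $U:=[n]\times\{0,1\}$. Let $P_{\rho}$ be the permutation obtained by substituting them into $\rho$, and let $\iota(t,b):=(t,1-b)$. A point $u\in U$ is \emph{good} if $P_{\rho_{0}}u=\iota u$, and there is a label $L$ with $P_{\rho}u=u$ for all $\rho\in L$. Otherwise it is \emph{bad}.
\end{defn}

Wiring problems are as hard as subgroup tests. The proof is in Appendix \ref{pf:wiring}.

\begin{prop}\label{prop:wiring}
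There is an algorithm which takes a Turing machine $T$ and outputs a wiring problem and a rational $\lambda\in(0,1)$ with the following properties. If $T$ halts, then some wiring has no bad points. If $T$ does not halt, then in every wiring, at least a fraction $\lambda$ of the points are bad.
\end{prop}

\section{The Source and the Channel of a Wiring Problem}\label{sec:construction}

Fix a wiring problem $\mathcal{W}$. Let $\ell(\rho)$ be the length of $\rho$, let $K_{s}$ be the set of words containing $s$, and let
\[
M:=\sum_{\rho\in K}\ell(\rho)=\sum_{s\in S}|K_{s}|.
\]
A word $\rho=s_{\ell}^{e_{\ell}}\cdots s_{1}^{e_{1}}$ with $e_{i}=\pm1$ has \emph{stages} $(\rho,0),\ldots,(\rho,\ell)$. A symbol $s$ has \emph{ends} $(s,0)$ and $(s,1)$. The symbol $s=s_{i}$ joins stages $i-1$ and $i$, and we record which end lies at which stage by
\[
\big(i(\rho,s,0),\,i(\rho,s,1)\big):=\begin{cases}
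(i-1,\,i) & \text{if }e_{i}=1,\\
(i,\,i-1) & \text{if }e_{i}=-1.
\end{cases}
\]

\subsection{One Prime for Each Receiver}

A \emph{type} is a stage or an end. Assign distinct primes $p_{a}$ to the types $a$, and let
\[
k:=\min_{a}p_{a}^{2},\qquad\GG:=\mathbb{F}_{2}^{k},\qquad\eta:=\frac{\log(k+1)}{k}\max_{a}p_{a}.
\]
For $\alpha,\alpha'\in\GG$, write $\alpha\sim_{a}\alpha'$ if $\mathrm{wt}(\alpha+\alpha')$ is a positive multiple of $p_{a}$. Two tuples of elements of $\GG$ are related by $\sim_{a}$ if some pair of corresponding components is. Since $p_{a}p_{a'}>k$ for $a\neq a'$,
\begin{equation}
\alpha\sim_{a'}\alpha'\quad\text{implies}\quad p_{a}\nmid\mathrm{wt}(\alpha+\alpha').\label{eq:primes}
\end{equation}

The following standard bound \cite{fw,haemers,alon} is the reason why a receiver of type $a$ cannot benefit from the other types. The proof is in Appendix \ref{pf:rank}.

\begin{lem}\label{lem:rank}
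Let $F\subseteq\GG^{r}$. Suppose that for all distinct $c,c'\in F$, there is $j\in[r]$ with $p_{a}\nmid\mathrm{wt}(c_{j}+c_{j}')$. Then $\log|F|\le\eta rk$.
\end{lem}

\subsection{The Source and the Channel}

Each letter consists of two cells, and each cell is a tuple of variables in $\GG$.

\begin{defn}\label{def:source}
A \emph{source cell} consists of variables $y_{\rho,s}$, $z_{\rho,s,0}$ and $z_{\rho,s,1}$ for $s\in S$ and $\rho\in K_{s}$. Write $\mathbf{y}_{s}:=(y_{\rho,s})_{\rho\in K_{s}}$ and $\mathbf{z}_{s,d}:=(z_{\rho,s,d})_{\rho\in K_{s}}$. Two source cells are distinguishable if one of the following holds:
\begin{itemize}
\item (Pipe) For some stage $a=(\rho,i)$ and some symbol $s$ of $\rho$, we have $y_{\rho,s}\sim_{a}y_{\rho,s}'$.
\item (Switch) For some end $a=(s,d)$, we have both $\mathbf{z}_{s,d}\sim_{a}\mathbf{z}_{s,d}'$ and $\mathbf{z}_{s,d}+\mathbf{y}_{s}\sim_{a}\mathbf{z}_{s,d}'+\mathbf{y}_{s}'$.
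\end{itemize}
A source letter is any pair of source cells, indexed by $b\in\{0,1\}$. Two letters are distinguishable if their $b$-th cells are distinguishable for some $b$. This defines the graphical hyperconfusion $\sY$.
\end{defn}

\begin{defn}\label{def:channel}
A \emph{channel cell} consists of variables $x_{\rho,i}$ for $0\le i\le\ell(\rho)$, variables $h_{\rho,i}$ for $2\le i\le\ell(\rho)$, and tuples $\mathbf{w}_{s,d}\in\GG^{K_{s}}$ for all ends. Write $\mathbf{x}_{s,d}:=(x_{\rho,i(\rho,s,d)})_{\rho\in K_{s}}$. Two channel cells are distinguishable if one of the following holds:
\begin{itemize}
\item (Noiseless link) Some $h_{\rho,i}$ differs from $h_{\rho,i}'$.
\item (Pipe) For some stage $a=(\rho,i)$, we have $x_{\rho,i}\sim_{a}x_{\rho,i}'$.
\item (Switch) For some end $a=(s,d)$, we have both $\mathbf{w}_{s,d}\sim_{a}\mathbf{w}_{s,d}'$ and $\mathbf{w}_{s,d}+\mathbf{x}_{s,d}\sim_{a}\mathbf{w}_{s,d}'+\mathbf{x}_{s,d}'$.
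\end{itemize}
A channel letter is a pair of channel cells such that, for each $b\in\{0,1\}$, there is a label $L$ with
\begin{equation}
x_{\rho_{0},\ell(\rho_{0})}(b)=x_{\rho_{0},0}(1-b),\qquad x_{\rho,\ell(\rho)}(b)=x_{\rho,0}(b)\quad\text{for all }\rho\in L.\label{eq:alphabet}
\end{equation}
Two letters are distinguishable if their $b$-th cells are distinguishable for some $b$. This defines the graphical hyperconfusion $\sX$.
\end{defn}

These definitions can be read as formulae in the sense of \cite{li}. Let $\mathsf{F}_{a}(V)$ be the graphical hyperconfusion which distinguishes two cells when their values of $V$ are related by $\sim_{a}$. The confusable pairs of source cells are those of
\[
\bigcap_{a=(\rho,i)}\mathsf{F}_{a}\big((y_{\rho,s})_{s}\big)\;\cap\;\bigcap_{a=(s,d)}\Big(\mathsf{F}_{a}(\mathbf{z}_{s,d})\cup\mathsf{F}_{a}(\mathbf{z}_{s,d}+\mathbf{y}_{s})\Big).
\]
The conjunction lists the receivers, and each switch is a disjunction.

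\subsection{Achievability and Converse}

A wiring gives a code in the following manner. Starting at any point, we follow a word $\rho$ through $\ell(\rho)$ source cells and $\ell(\rho)+1$ channel cells. One source variable on this route is copied to all of its channel cells, and the noiseless link carries its differences from the other source variables. If the route returns to its starting point, then the corresponding equality in (\ref{eq:alphabet}) holds automatically. The proof is in Appendix \ref{pf:achieve}.

\begin{prop}[Achievability]\label{prop:achieve}
If a wiring of size $n$ has no bad points, then $\sX^{\otimes n}\sqsubseteq\sY^{\otimes n}$.
\end{prop}

The main work is to show that every code of nearly the same rate yields a wiring. The proof is in Appendix \ref{pf:converse}, and uses the lemmas of the next section.

\begin{prop}[Converse]\label{prop:converse}
A constant $C\ge1$ can be computed from $\mathcal{W}$ such that the following holds for every choice of primes, every $\delta\in(0,1)$ and every $n\ge1$. If $\sX^{\otimes n}\sqsubseteq\sY^{\otimes m}$ with $m\ge(1-\delta)n$, then there is a wiring of size $n$ whose fraction of bad points is at most $C(\delta+\eta)$.
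\end{prop}

\section{Reading Permutations from a Code}\label{sec:reading}

\subsection{A Large Subcode}

Fix a code as in Proposition \ref{prop:converse}. Let $N:=2n$ and $\epsilon:=\delta+\eta$, and note that $\epsilon\ge1/k$. From now on, $O(\epsilon)$ denotes a quantity of absolute value at most $c\epsilon$, where $c$ can be computed from $\mathcal{W}$ alone.

If $m>n$, we fix $m-n$ source letters and assume $m=n$. We then append $n-m$ zero letters to each source sequence. The source cells and the channel cells are now both indexed by $U=[n]\times\{0,1\}$, and the encoder is defined on at least $2^{3MNk(1-\delta)}$ source sequences.

For each source sequence, choose labels $(L(u))_{u\in U}$ for which its codeword satisfies (\ref{eq:alphabet}). There are $|\mathcal{L}|^{N}$ choices of labels, and $2^{(M-|K|)Nk}$ values of the variables $h$. Let $\mathcal{C}$ be a largest set of source sequences on which the labels and the variables $h$ are constant. Let $\omega$ be uniform on $\mathcal{C}$. We measure entropy in units of $Nk$ bits, writing $\bH:=H/(Nk)$ and $\bar{I}:=I/(Nk)$. Then
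\begin{equation}
\bH(\omega)\ge|K|+2M-O(\epsilon).\label{eq:size}
\end{equation}

The source sequence and its codeword give the random variables
\[
X_{\rho,i}:=(x_{\rho,i}(u))_{u\in U},\qquad Y_{\rho,s}:=(y_{\rho,s}(v))_{v\in U},\qquad Z_{s,d}:=(\mathbf{z}_{s,d}(v))_{v\in U}.
\]
Let $Y_{\rho}$ be the tuple of all $Y_{\rho,s}$ with $s$ in $\rho$, and let $X_{\rho,s,d}:=X_{\rho,i(\rho,s,d)}$.

We write $A\dec B$ if $\bH(B|A)=O(\epsilon)$. A \emph{random set} is a subset of $U$, and a \emph{random pattern} is an element of $\{0,1\}^{U}$. Both may have an arbitrary joint distribution with $\omega$, and both satisfy $\bH\le1/k\le\epsilon$. For a random $V\in\GG^{U}$ and a random set $I$, let $V[I]$ be the pair consisting of $I$ and the restriction of $V$ to $I$. We use the following rules.
\begin{itemize}
\item[(R1)] The relation $\dec$ is transitive, provided that the number of steps is bounded in terms of $\mathcal{W}$.
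\item[(R2)] If $A\dec B$ and $\bH(B)\ge\bH(A)-O(\epsilon)$, then $B\dec A$.
\item[(R3)] We have $\bH(V[I])\le\EE|I|/N+O(\epsilon)$. If $\bH(V)\ge1-O(\epsilon)$, then $\bH(V[I])=\EE|I|/N+O(\epsilon)$.
\item[(R4)] We have $V\dec V[I]$. If $\EE|I'\backslash I|=O(\epsilon)N$, then $V[I]\dec V[I']$.
\end{itemize}
All four follow from the chain rule. For the second part of (R3), use $\bH(V)\le\bH(V[I])+\bH(V[U\backslash I])$.

\subsection{Each Receiver Must Decode}

For an end $(s,d)$ and patterns $\tau,\sigma$, consider what remains after selecting one side of each switch:
\[
W^{\tau}:=\Big(\tau,\big(\mathbf{w}_{s,d}(u)+\tau_{u}\mathbf{x}_{s,d}(u)\big)_{u\in U}\Big),\qquad Z^{\sigma}:=\Big(\sigma,\big(\mathbf{z}_{s,d}(v)+\sigma_{v}\mathbf{y}_{s}(v)\big)_{v\in U}\Big).
\]
The next lemma says that the receiver of each type can decode its part of the source. The proof is in Appendix \ref{pf:decode}.

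\begin{lem}[Decoding]\label{lem:decode}
For each stage $(\rho,i)$, we have $X_{\rho,i}\dec Y_{\rho}$. For each end $(s,d)$, there is a function $\sigma(\cdot,\cdot):\mathcal{C}\times\{0,1\}^{U}\to\{0,1\}^{U}$ such that $W^{\tau}\dec Z^{\sigma(\omega,\tau)}$ for every random pattern $\tau$.
\end{lem}

By (\ref{eq:size}), these receivers have almost no capacity to spare. Assign the \emph{nominal size} $1$ to $Y_{\rho}$, and $|K_{s}|$ to $Z_{s,d}$. The proof of the next lemma is also in Appendix \ref{pf:decode}.

\begin{lem}[Tightness]\label{lem:tight}
For any subfamily of the variables $Y_{\rho}$ and $Z_{s,d}$, the joint entropy $\bH$ equals the sum of the nominal sizes, up to $O(\epsilon)$. Moreover, $\bH(X_{\rho,i})\ge1-O(\epsilon)$ and $Y_{\rho}\dec X_{\rho,i}$ for each stage.
\end{lem}

\subsection{Switches are Rigid}

Flipping the channel switches on a set $I$ reveals the variables $x$ on $I$. The decoder responds by flipping the source switches on a set $J$, which reveals the variables $y$ on $J$. The following lemma compares these two pieces of information. The proof is in Appendix \ref{pf:transfer}.

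\begin{lem}[Transfer]\label{lem:transfer}
Fix an end $(s,d)$ and $\rho\in K_{s}$. For random patterns $\tau,\tau'$, let $I$ be the set where $\tau$ and $\tau'$ differ, and let $J$ be the set where $\sigma(\omega,\tau)$ and $\sigma(\omega,\tau')$ differ. Then
\[
Y_{\rho,s}[J]\dec X_{\rho,s,d}[I],\qquad\EE|J|\ge\EE|I|-O(\epsilon)N.
\]
\end{lem}

Thus, on average, the map $\tau\mapsto\sigma(\omega,\tau)$ hardly contracts Hamming distances. This forces it to be close to a signed permutation of the coordinates. The proof is in Appendix \ref{pf:rigid}.

\begin{lem}[Rigidity]\label{lem:rigid}
For each end $(s,d)$, there is a permutation $\pi_{s,d}$ of $U$, which is a function of $\omega$, such that for every $\rho\in K_{s}$ and every random set $I$,
\[
Y_{\rho,s}[\pi_{s,d}(I)]\dec X_{\rho,s,d}[I]\qquad\text{and}\qquad X_{\rho,s,d}[I]\dec Y_{\rho,s}[\pi_{s,d}(I)].
\]
\end{lem}

The permutation is allowed to depend on the source sequence, and we never need to bound its entropy. It does not depend on $\rho$, because all words containing $s$ share one switch. The wiring in Proposition \ref{prop:converse} is $P_{s}:=\pi_{s,1}^{-1}\pi_{s,0}$ for a suitable $\omega$.

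\appendix

\subsection{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:main} and \ref{cor:spectrum}}\label{pf:main}

Given $T$, compute $\mathcal{W}$ and $\lambda$ by Proposition \ref{prop:wiring}, and $C$ by Proposition \ref{prop:converse}. Let $\delta:=\lambda/(3C)$. If there are $q$ types, assign to them $q$ consecutive primes starting from a prime $p$. Then $k=p^{2}$, and the largest prime is at most $2^{q}p$ by Bertrand's postulate. Hence, we can find $p$ with $\eta\le\delta$. Output $\sX$, $\sY$ and $\delta$.

If $T$ halts, then Proposition \ref{prop:achieve} applies. If $T$ does not halt, then a code with $m\ge(1-\delta)n$ would give a wiring whose fraction of bad points is at most $2\lambda/3$, which is impossible. This proves Theorem \ref{thm:main}.

For Corollary \ref{cor:main}, an approximation within $\delta/3$ would decide whether $T$ halts. So would a blocklength bound for $\gamma=\delta/3$, since we could search all encoders up to that length for a rate above $1-\delta$. For the last statement, suppose that a bound below $1$ is listed whenever the ratio is below $1$. Then $T$ does not halt exactly when such a bound is listed. This would make the non-halting machines recursively enumerable.

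For Corollary \ref{cor:spectrum}, let $\mathsf{N}_{c}$ be the noiseless channel with $c$ inputs. The duality theorem of \cite{zuiddam} states that $\phi(\mathsf{A})\ge\phi(\mathsf{B})$ for all $\phi\in\Phi$ if and only if $\mathsf{A}^{\otimes n}\otimes\mathsf{N}_{c_{n}}\sqsubseteq\mathsf{B}^{\otimes n}$ for some sequence $c_{n}=2^{o(n)}$.

Our $\sX$ has a distinguishable pair. Indeed, $\eta<1$ gives $p_{a}\le k$, so we may change one $\mathbf{w}_{s,d}$ in the zero letter to a related tuple. Hence, $\phi(\sX)\ge2$, and $o(n)$ uses of $\sX$ can replace $\mathsf{N}_{c_{n}}$.

If $T$ halts, then $\phi(\sY)\le\phi(\sX)$ for all $\phi$. If $T$ does not halt, write $1-\delta/2=m_{0}/n_{0}$. If $\phi(\sX)^{n_{0}}\ge\phi(\sY)^{m_{0}}$ held for all $\phi$, duality would give $\CR(\sX/\sY)\ge1-\delta/2$, which is false. Therefore, some $\phi$ satisfies
\[
\phi(\sY)>\phi(\sX)^{1+\delta/2}\ge2^{\delta/2}\phi(\sX)\ge\phi(\sX)+\delta/2.
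\]
An approximation within Hausdorff distance $\delta/10$ separates the two cases.

\subsection{Proof of Proposition \ref{prop:wiring}}\label{pf:wiring}

Take the test of Theorem \ref{thm:bclv}. We may assume $\mathcal{A}\neq\emptyset$. To arrange this, add the empty word to $K_{0}$ and to each member of $\mathcal{A}$, and then add $\emptyset$ to $\mathcal{A}$. This does not change which points pass.

We first construct a problem in which symbols may repeat within a word. Add to $S_{0}$ a symbol $j$, and symbols $c_{g,1},c_{g,2}$ for each $g\in K_{0}$. Let $\rho_{0}:=j$. A label is specified by a set $F\in\mathcal{A}$, together with an index $i\in\{1,2\}$ and a bit $e$ for each $g\in K_{0}\backslash F$. At a point $u$, it requires $gu=u$ for $g\in F$. For $g\notin F$ and $c=c_{g,i}$, it requires
\begin{equation}
gju=jgu,\qquad cu=j^{e}u,\qquad cgu=gjcu.\label{eq:move}
\end{equation}
An equation $g_{1}u=g_{2}u$ is recorded as the word $g_{2}^{-1}g_{1}$, and empty words are omitted.

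Suppose that all points of an action on $[n]$ pass. Let $S_{0}$ act on the first coordinate of $U$, and let $j$ act as $\iota$. For each $g$, color the cycles of $g$ by a map $\chi_{g}:[n]\to\{0,1\}^{2}$ such that $\chi_{g}(gt)\neq\chi_{g}(t)$ whenever $gt\neq t$. Three colors suffice for this. Let $c_{g,i}(t,b):=(t,b+\chi_{g}(t)_{i})$, with addition modulo $2$. If $gt\neq t$, then (\ref{eq:move}) holds at $(t,b)$ for an index $i$ where the two colors differ, with $e=\chi_{g}(t)_{i}$. Hence, all points are good.

Conversely, consider any wiring, and suppose that $u$ and $\iota u$ are both good. Then $j$ exchanges $u$ and $\iota u$. Let $F$ come from a label satisfied at $u$, and suppose that $gu=u$ for some $g\notin F$. By the first equation in (\ref{eq:move}), $g$ also fixes $\iota u$. By the second, $cu$ and $jcu$ are the two points $u,\iota u$ in some order. The third equation then gives $cu=jcu$, a contradiction. Hence, the words of $K_{0}$ fixing $u$ are exactly those of $F$, and $u$ passes. If $T$ does not halt, the fraction of bad points is therefore at least $\lambda_{0}/2$.

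We now remove repetitions. Let $r$ be the total length of the words appearing in labels. Replace each occurrence of a symbol $s$ in these words by a new symbol $s'$, keeping the exponent, and add the word $s^{-1}s'$ to every label. Delete unused symbols. A wiring without bad points extends to the new problem by $P_{s'}:=P_{s}$.

Conversely, suppose a wiring of the new problem has a fraction $\beta$ of bad points. Each $P_{s'}$ agrees with $P_{s}$ on the good points. Hence, $P_{s'}^{\pm1}$ and $P_{s}^{\pm1}$ differ on at most a fraction $\beta$ of the points. An old word of length $\ell$ and its replacement then differ on at most a fraction $\ell\beta$. The old problem thus has at most a fraction $(r+1)\beta$ of bad points. We may take $\lambda:=\min\{\lambda_{0},1\}/(2r+2)$.

\subsection{Proof of Lemma \ref{lem:rank}}\label{pf:rank}

Over $\mathbb{F}_{p_{a}}$, let $Q(\alpha,\alpha'):=1-\mathrm{wt}(\alpha+\alpha')^{p_{a}-1}$. This is $1$ if $p_{a}$ divides the weight, and $0$ otherwise. For fixed $\alpha'$, the weight is an affine function of $\alpha\in\{0,1\}^{k}$. Hence, each column of $Q$ is a multilinear polynomial of degree less than $p_{a}$, and $Q$ has rank at most $(k+1)^{p_{a}}\le2^{\eta k}$. By assumption, the submatrix of $Q^{\otimes r}$ indexed by $F$ is the identity. Therefore, $|F|\le2^{\eta rk}$.

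\subsection{Proof of Proposition \ref{prop:achieve}}\label{pf:achieve}

Let $\pi_{s,0}$ be the identity, and $\pi_{s,1}:=P_{s}^{-1}$. For $\rho=s_{\ell}^{e_{\ell}}\cdots s_{1}^{e_{1}}$ and $u\in U$, define the \emph{route} of $(\rho,u)$ by $u_{0}:=u$ and $u_{i}:=P_{s_{i}}^{e_{i}}u_{i-1}$. Let $v_{i}:=u_{i-1}$ if $e_{i}=1$, and $v_{i}:=u_{i}$ if $e_{i}=-1$. Then
\begin{equation}
\pi_{s_{i},d}\big(u_{i(\rho,s_{i},d)}\big)=v_{i}\qquad\text{for }d=0,1.\label{eq:route}
\end{equation}
For fixed $\rho$ and $i$, the maps $u\mapsto u_{i}$ and $u\mapsto v_{i}$ are bijections. We encode by setting, for each route and each end,
\begin{align*}
x_{\rho,i}(u_{i}) & :=y_{\rho,s_{1}}(v_{1}) &  & \text{for }0\le i\le\ell,\\
h_{\rho,i}(u) & :=y_{\rho,s_{1}}(v_{1})+y_{\rho,s_{i}}(v_{i}) &  & \text{for }2\le i\le\ell,\\
\mathbf{w}_{s,d}(u) & :=\mathbf{z}_{s,d}(\pi_{s,d}u).
\end{align*}
We have $x_{\rho,\ell}(P_{\rho}u)=x_{\rho,0}(u)$. Since every point is good, (\ref{eq:alphabet}) holds, and the codeword consists of channel letters.

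Consider two distinguishable source sequences. If their variables $h$ differ, then the codewords are distinguishable. Otherwise, let $\Delta$ denote the difference between the two values of a variable. Along each route, all $\Delta y_{\rho,s_{i}}(v_{i})$ and all $\Delta x_{\rho,i'}(u_{i'})$ are equal. Recall that $\sim_{a}$ depends only on the difference.

If the source pipe of type $(\rho,i')$ distinguishes the sequences at the variable $y_{\rho,s_{i}}(v_{i})$, then the channel pipe of that type distinguishes the codewords at $u_{i'}$. If the source switch of type $(s,d)$ distinguishes them at $v$, let $u:=\pi_{s,d}^{-1}v$. Then $\Delta\mathbf{w}_{s,d}(u)=\Delta\mathbf{z}_{s,d}(v)$, and (\ref{eq:route}) gives $\Delta\mathbf{x}_{s,d}(u)=\Delta\mathbf{y}_{s}(v)$. Hence, the channel switch distinguishes the codewords at $u$.

\subsection{Proof of Lemmas \ref{lem:decode} and \ref{lem:tight}}\label{pf:decode}

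For a stage $a=(\rho,i)$, call two source sequences \emph{$a$-separated} if they have different values of $Y_{\rho}$. For an end $a=(s,d)$, call them $a$-separated if at some position, both $\mathbf{z}_{s,d}$ and $\mathbf{z}_{s,d}+\mathbf{y}_{s}$ differ.

We first prove the following claim. Suppose that the members of $F\subseteq\mathcal{C}$ are pairwise $a$-separated, and that no two of their codewords are distinguished by a pipe or switch of type $a$. Then
\begin{equation}
\log|F|\le O(\epsilon)Nk.\label{eq:claim}
\end{equation}

To each member of $F$, associate a list of elements of $\GG$, ranging over all positions. The source part of the list contains the entries of $Y_{\rho}$ if $a=(\rho,i)$, and the components of $\mathbf{z}_{s,d}$ and $\mathbf{z}_{s,d}+\mathbf{y}_{s}$ if $a=(s,d)$. The channel part contains $x_{a'}$ for each stage $a'\neq a$, and the components of $\mathbf{w}_{a'}$ for each end $a'\neq a$. The length of the list is at most $N$ times a constant depending on $\mathcal{W}$.

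Suppose that for two distinct members, the difference at every entry of the list has weight divisible by $p_{a}$. Then any source entries that differ are related by $\sim_{a}$. Since the two sequences are $a$-separated, they are distinguishable, and so are their codewords. The variables $h$ are constant on $\mathcal{C}$, and type $a$ is excluded by assumption. Hence, some channel entries of the list are related by $\sim_{a'}$ with $a'\neq a$. This contradicts (\ref{eq:primes}). Lemma \ref{lem:rank} therefore applies, and gives (\ref{eq:claim}).

For a stage $a=(\rho,i)$, fix a value of $X_{\rho,i}$, and let $F$ contain one sequence for each compatible value of $Y_{\rho}$. The claim gives $X_{\rho,i}\dec Y_{\rho}$.

For an end $a=(s,d)$, fix a pattern $\tau$ and a value of $W^{\tau}$. Within this class of sequences, one side of each channel switch of type $a$ is constant, so these switches distinguish no pair. Let $F$ be a maximal pairwise $a$-separated subset of the class. Then (\ref{eq:claim}) holds. By maximality, each $\omega$ in the class fails to be $a$-separated from some $\omega'\in F$, possibly $\omega$ itself. This means that $\omega$ and $\omega'$ have the same value of $Z^{\sigma}$ for some pattern $\sigma$. Let $\sigma(\omega,\tau)$ be such a pattern.

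Given $W^{\tau}$ and $\sigma(\omega,\tau)$, the variable $Z^{\sigma(\omega,\tau)}$ takes at most $|F|$ values. This bound holds for every value of $\tau$, so it also applies when $\tau$ is random and depends on $\omega$. Since a pattern has $\bH\le\epsilon$, Lemma \ref{lem:decode} follows.

For Lemma \ref{lem:tight}, we have $\bH(Y_{\rho})\le\bH(X_{\rho,0})+O(\epsilon)\le1+O(\epsilon)$, and $\bH(Z_{s,d})\le|K_{s}|$. This gives the upper bound for any subfamily. The whole family determines $\omega$, and its nominal sizes sum to $|K|+2M$. Subtracting the upper bound for the complementary subfamily from (\ref{eq:size}) gives the lower bound. In particular, $\bH(Y_{\rho})\ge1-O(\epsilon)$. The remaining statements follow from $X_{\rho,i}\dec Y_{\rho}$, $\bH(X_{\rho,i})\le1$ and (R2).

\subsection{Proof of Lemma \ref{lem:transfer}}\label{pf:transfer}

Write $X:=X_{\rho,s,d}$, $Y:=Y_{\rho,s}$, $\sigma:=\sigma(\omega,\tau)$ and $\sigma':=\sigma(\omega,\tau')$. Let
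\[
R:=\big(Z^{\sigma},(Y_{\rho'})_{\rho'\neq\rho}\big).
\]
The pair $(R,Y_{\rho})$ determines $Z_{s,d}$ and all $Y_{\rho'}$. By Lemma \ref{lem:tight},
\[
\bH(R,Y_{\rho})\ge|K|+|K_{s}|-O(\epsilon).
\]
On the other hand, $\bH(Z^{\sigma})\le|K_{s}|+\epsilon$, and $\bH(Y_{\rho'})\le1+O(\epsilon)$ for each $\rho'$. Comparing these bounds gives
\begin{equation}
\bH(Z^{\sigma})\ge|K_{s}|-O(\epsilon),\qquad\bar{I}(Y_{\rho};R)=O(\epsilon).\label{eq:indep}
\end{equation}
Since $W^{\tau}\dec Z^{\sigma}$ and $\bH(W^{\tau})\le|K_{s}|+\epsilon$, rule (R2) gives $Z^{\sigma}\dec W^{\tau}$. The same argument gives $Z^{\sigma'}\dec W^{\tau'}$.

The variable $Z^{\sigma'}$ is obtained from $Z^{\sigma}$ by flipping the pattern on $J$ and adding $\mathbf{y}_{s}(v)$ at the positions $v\in J$. Hence, $(Y[J],R)$ determines both $Z^{\sigma}$ and $Z^{\sigma'}$. Also, $(W^{\tau},W^{\tau'})$ determines $X[I]$. Therefore, $(Y[J],R)\dec X[I]$.

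It remains to remove $R$. By Lemma \ref{lem:tight} and (R4), $Y_{\rho}\dec(X[I],Y[J])$. Using (\ref{eq:indep}),
\begin{align*}
\bH(X[I]\,|\,Y[J]) & \le\bH(X[I]\,|\,Y[J],R)+\bar{I}(X[I],Y[J];R)\\
 & \le O(\epsilon)+\bar{I}(Y_{\rho};R)+\bH(X[I],Y[J]\,|\,Y_{\rho})\\
 & =O(\epsilon).
\end{align*}
Finally, $\bH(X)\ge1-O(\epsilon)$, so (R3) gives
\[
\EE|I|/N\le\bH(X[I])+O(\epsilon)\le\bH(Y[J])+O(\epsilon)\le\EE|J|/N+O(\epsilon).
\]

\subsection{Proof of Lemma \ref{lem:rigid}}\label{pf:rigid}

We use the Friedgut-Kalai-Naor theorem \cite{fkn} in the form given in \cite[Section 2.5]{odonnell}. There is an absolute constant $c_{0}$ with the following property. If $f:\{0,1\}^{U}\to\{-1,1\}$ has Fourier weight $\sum_{|B|=1}\hat{f}(B)^{2}=1-\beta$, then $f$ differs from some function $\tau\mapsto\pm(-1)^{\tau_{u}}$ on at most a fraction $c_{0}\beta$ of its inputs.

Fix an end $(s,d)$. For each $\omega$ and $v\in U$, let $f_{\omega,v}(\tau):=(-1)^{\sigma(\omega,\tau)_{v}}$, and let $1-\beta_{\omega,v}$ be its Fourier weight on singletons. Let $\tau$ be uniform, and let $I$ contain each point independently with probability $3/4$, with $\omega,\tau,I$ independent. Let $\tau':=\tau+\mathbf{1}_{I}$. Then
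\[
\EE\big[f_{\omega,v}(\tau)f_{\omega,v}(\tau')\,\big|\,\omega\big]=\sum_{B\subseteq U}\Big(-\frac{1}{2}\Big)^{|B|}\hat{f}_{\omega,v}(B)^{2}\ge-\frac{1-\beta_{\omega,v}}{2}-\frac{\beta_{\omega,v}}{8}.
\]
For the set $J$ of Lemma \ref{lem:transfer}, this says that $\mathbb{P}(v\in J\,|\,\omega)\le3/4-3\beta_{\omega,v}/16$. The same lemma gives $\EE|J|\ge3N/4-O(\epsilon)N$. Hence, $\EE\sum_{v}\beta_{\omega,v}=O(\epsilon)N$.

By the Friedgut-Kalai-Naor theorem, there are a map $\kappa:U\to U$ and bits $\theta_{v}$, all functions of $\omega$, with the following property. Whenever $\tau$ is uniform and independent of $\omega$,
\begin{equation}
\EE\big|\{v:\,\sigma(\omega,\tau)_{v}\neq\tau_{\kappa(v)}+\theta_{v}\}\big|=O(\epsilon)N.\label{eq:dictator}
\end{equation}

Now let $I$ be any random set, possibly depending on $\omega$. Take $\tau$ uniform and independent of $(\omega,I)$, and let $\tau':=\tau+\mathbf{1}_{I}$. Then $\tau'$ is also uniform and independent of $\omega$, so (\ref{eq:dictator}) holds for both patterns. Outside the two exceptional sets, we have $v\in J$ if and only if $\kappa(v)\in I$. Therefore,
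\begin{equation}
\EE|J\triangle\kappa^{-1}(I)|=O(\epsilon)N.\label{eq:J}
\end{equation}

Apply this to $I=U\backslash\kappa(U)$, for which $\kappa^{-1}(I)$ is empty. Lemma \ref{lem:transfer} gives $\EE|U\backslash\kappa(U)|=O(\epsilon)N$. We can turn $\kappa$ into a bijection by changing $|U\backslash\kappa(U)|$ of its values. Let $\pi_{s,d}$ be the inverse of this bijection.

For every random set $I$, (\ref{eq:J}) now gives $\EE|J\triangle\pi_{s,d}(I)|=O(\epsilon)N$. By (R4) and Lemma \ref{lem:transfer},
\[
Y_{\rho,s}[\pi_{s,d}(I)]\dec Y_{\rho,s}[J]\dec X_{\rho,s,d}[I].
\]
By (R3), the first variable has $\bH\le\EE|I|/N+O(\epsilon)$, and the last has $\bH\ge\EE|I|/N-O(\epsilon)$. Rule (R2) gives the reverse relation.

\subsection{Proof of Proposition \ref{prop:converse}}\label{pf:converse}

Let $P_{s}:=\pi_{s,1}^{-1}\pi_{s,0}$, which is a wiring depending on $\omega$. Fix $\rho=s_{\ell}^{e_{\ell}}\cdots s_{1}^{e_{1}}$. For $s=s_{i}$, let $(s,d)$ be the end at stage $i-1$, and $(s,d')$ the end at stage $i$. Then $\pi_{s,d'}^{-1}\pi_{s,d}=P_{s}^{e_{i}}$. Applying Lemma \ref{lem:rigid} at both ends gives, for every random set $I$,
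\[
X_{\rho,i-1}[I]\dec Y_{\rho,s}[\pi_{s,d}(I)]\dec X_{\rho,i}[P_{s}^{e_{i}}(I)].
\]
Following the whole word, we obtain
\begin{equation}
X_{\rho,0}[I]\dec X_{\rho,\ell}[P_{\rho}(I)].\label{eq:follow}
\end{equation}

For $\rho\neq\rho_{0}$, let $B_{\rho}:=\{u:\,\rho\in L(u)\}$, and let $\iota_{\rho}$ be the identity. For $\rho=\rho_{0}$, let $B_{\rho}:=U$ and $\iota_{\rho}:=\iota$. By (\ref{eq:alphabet}),
\begin{equation}
x_{\rho,\ell}(u)=x_{\rho,0}(\iota_{\rho}u)\qquad\text{for all }u\in B_{\rho}.\label{eq:equal}
\end{equation}
Consider the random set of violations
\[
D_{\rho}:=\{u\in B_{\rho}:\,P_{\rho}^{-1}u\neq\iota_{\rho}u\}.
\]
Say that $u,u'\in D_{\rho}$ conflict if $P_{\rho}^{-1}u=\iota_{\rho}u'$ or $P_{\rho}^{-1}u'=\iota_{\rho}u$. Each point conflicts with at most two points, and not with itself. Hence, we can greedily choose $D\subseteq D_{\rho}$ with $|D|\ge|D_{\rho}|/3$ such that $I:=P_{\rho}^{-1}(D)$ and $I':=\iota_{\rho}(D)$ are disjoint.

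By (\ref{eq:follow}) and (\ref{eq:equal}), we have $X_{\rho,0}[I]\dec X_{\rho,0}[I']$. Since $\bH(X_{\rho,0})\ge1-O(\epsilon)$, rule (R3) gives
\[
2\,\EE|D|/N\le\bH(X_{\rho,0}[I\cup I'])+O(\epsilon)\le\bH(X_{\rho,0}[I])+O(\epsilon)\le\EE|D|/N+O(\epsilon).
\]
Therefore, $\EE|D_{\rho}|=O(\epsilon)N$.

A point $u$ is good if $\iota u\notin D_{\rho_{0}}$ and $u\notin D_{\rho}$ for all $\rho\neq\rho_{0}$. Indeed, the first condition gives $P_{\rho_{0}}u=\iota u$, and the second gives $P_{\rho}u=u$ for all $\rho\in L(u)$. The expected number of bad points is thus at most $\sum_{\rho}\EE|D_{\rho}|=O(\epsilon)N$, and some $\omega\in\mathcal{C}$ attains this bound.

Every implied constant above was obtained from $M$, $|K|$, $|\mathcal{L}|$ and the absolute constant $c_{0}$ by explicit operations. Hence, $C$ can be computed from $\mathcal{W}$.

\end{document}
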